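# The sharp Sobolev threshold in the CLT for Wigner matrices and their evolving submatrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin proved a joint central limit theorem for traces of polynomials of submatrices of a time-dependent Wigner matrix. Under the same hypotheses on the entries, we prove it for test functions in $H^s$ for every $s>1/2$, and show that it fails at $s=1/2$. The main step is the bound $\operatorname{Var}\operatorname{Tr}f(H)\le C\|f\|_{H^s}^2$, which is new already for a single matrix. The entries may be discrete, and $f$ may be rough at the spectral edges.

## 1. Results

Let $\mathbb F=\mathbb R$ if $\beta=1$ and $\mathbb F=\mathbb C$ if $\beta=2$. A *Wigner matrix* is a Hermitian matrix $H=N^{-1/2}(X_{ab})_{a,b\le N}$ over $\mathbb F$ with independent entries $X_{ab}\sim Z$ for $a<b$ and $X_{aa}\sim Y$. Here $Z,Y$ are centered with all moments finite, $\mathbb E|Z|^2=1$, and $\mathbb EZ^2=0$ if $\beta=2$. Put
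$$\|f\|_{H^s}^2=\int(1+\xi^2)^s|\hat f(\xi)|^2d\xi,\qquad a_k(f)=\frac2\pi\int_0^\pi f(2\cos\theta)\cos k\theta\,d\theta .$$

### Borodin's theorem

In [B], the entries of an infinite Hermitian matrix $X(t)$ are independent copies of centered processes $Z(t)$ above the diagonal and $Y(t)$ on it, with all moments bounded in $t$. The function $c(t,u)=\frac\beta2\mathbb EY(t)Y(u)$ is nonnegative, $c(t,t)=1$, and
$$\mathbb EZ(t)\overline{Z(u)}=c(t,u),\qquad \mathbb E|Z(t)Z(u)|^2=1+\tfrac2\beta c(t,u)^2 .$$
If $\beta=2$, also $\mathbb EZ(t)Z(u)=0$.

Fix times $t_1,\dots,t_m$. Let $B_p=B_p(L)\subset\mathbb N$ satisfy $|B_p|/L\to b_p>0$ and $|B_p\cap B_q|/L\to b_{pq}$. Let $H_p=L^{-1/2}X_{B_p}(t_p)$ be the rescaled principal submatrices. The main theorem of [B] (Theorem 2″, in the form given by Proposition 3 there) states that, for **polynomials** $f_p$, the vector
$$\big(\operatorname{Tr}f_p(H_p)-\mathbb E\operatorname{Tr}f_p(H_p)\big)_{p\le m}\tag{1.1}$$
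converges in law and in moments to a centered Gaussian vector with covariance
$$\frac1{2\beta}\sum_{k\ge1}k\,a_k\big(f_p(\sqrt{b_p}\,\cdot)\big)\,a_k\big(f_q(\sqrt{b_q}\,\cdot)\big)\Big(\frac{c(t_p,t_q)b_{pq}}{\sqrt{b_pb_q}}\Big)^k.\tag{1.2}$$

### The best previous results

For submatrices at a fixed time, Li, Reed and Soshnikov [LRS] allow $f_p\in H^s$ with $s>11/2$ under six moments, and $s>5/2$ for Gaussian entries.

For a single matrix, the following is known.

- Shcherbina [Sh] obtained $s>3/2$ under fourth moment conditions.
- Sosoe and Wong [SW] obtained $s>1$ for general light-tailed entries, and Hölder exponents above $1/2$ for special complex ensembles.
- Kopel [Ko] showed for the GUE and bounded $f$ that finiteness of the limiting variance suffices. This condition was suggested by Johansson [J].
- Landon and Sosoe [LS] obtained $s>1/2$ under two restrictions: the entries have **smooth subgaussian densities**, and $f$ is **supported in the bulk** or smooth near the edges. They describe the Sobolev result for discrete ensembles as "out of reach of current methods".

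The recent work [CL] on Sobolev convergence of the counting function has the same two restrictions. The preprint [Z] on Gaussian $\beta$-ensembles is restricted to the bulk.

### What is new

**Theorem A.** *In Borodin's setting, let $s>1/2$. Let each $f_p$ be a real, polynomially bounded Borel function that agrees near $[-2\sqrt{b_p},2\sqrt{b_p}]$ with a continuous function in $H^s(\mathbb R)$. Then (1.1) converges in law, together with its covariance matrix, to the centered Gaussian vector with covariance (1.2).*

This rests on the next theorem, which removes both restrictions of [LS].

**Theorem B.** *For every Wigner ensemble and every $s>1/2$ there is $C$ such that, for all $N$ and all real $f\in H^s(\mathbb R)$,*
$$\operatorname{Var}\operatorname{Tr}f(H)\le C\|f\|_{H^s}^2 .$$
*Consequently $\operatorname{Tr}f(H)-\mathbb E\operatorname{Tr}f(H)$ converges in law to a centered Gaussian with variance*
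$$\mathcal V(f)=\tfrac14\mathbb EY^2\,a_1(f)^2+\tfrac12(\mathbb E|Z|^4-1)\,a_2(f)^2+\tfrac1{2\beta}\sum_{k\ge3}k\,a_k(f)^2 .$$

**Theorem C.** *If $Z$ and $Y$ take finitely many values, there is a continuous compactly supported $f\in H^{1/2}(\mathbb R)$ with $\mathcal V(f)<\infty$ for which $\operatorname{Tr}f(H)-\mathbb E\operatorname{Tr}f(H)$ is not tight.*

Borodin's class contains such ensembles. For example, take time-independent entries with $Y=\pm\sqrt2$, $\mathbb P(Z=0)=2/3$ and $\mathbb P(Z=\pm\sqrt3)=1/6$ each. So the range $s>1/2$ is exact in Theorems A and B. We do not decide the endpoint for continuous entry laws, and we keep Borodin's assumption that all moments are finite.

**Corollary D.** *The centered height functions $x\mapsto\#\{\text{eigenvalues of }H_p\ge x\}-\mathbb E\#\{\cdots\}$, $p\le m$, converge jointly in law in $H^{-r}(I)$, for every $r>0$ and every bounded interval $I$. The limit is the Gaussian field determined by (1.2).*

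### Method and credit

As in [SW, LS], we split $f$ by frequency.

Up to frequency $N^{1+\delta}$ we couple two Dyson Brownian motions. This idea comes from [BEYY], was developed in [Bo, LX], and was applied to this problem in [LS]. We need only an $\ell^2$ homogenization estimate, which we prove up to the edges using a feedback term like that in data assimilation [AOT]. We then remove the Gaussian component by combining moment matching [TV] with Richardson extrapolation.

Between $N^{1+\delta}$ and $N^{2-\delta}$, resampling a sparse set of entries replaces smoothness of the entry law. This requires that eigenvectors have no arithmetic structure, which we prove by a net argument in the style of [RV, NTV]. It also yields a Wegner estimate, which handles all higher frequencies as in [LS].

## 2. Conventions and known inputs

We take $N$ large, since Theorem B is trivial for bounded $N$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. A quantity of that size is *negligible*. We write $X\prec Y$ if $|X|\le N^\epsilon Y$ w.o.p. for every $\epsilon>0$. The symbol $\|\cdot\|$ denotes the $L^2$, Euclidean or operator norm. The *frequencies* of $f$ are the points of $\operatorname{supp}\hat f$. The letter $G$ denotes a GOE or GUE matrix, with density proportional to $e^{-\beta N\operatorname{Tr}G^2/4}$.

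**Rigidity and delocalization** ([EYY]; [BK, Theorems 2.9, 2.10]). Let $\gamma_k^{\rm cl}$ be the $k/N$-quantile of the semicircle law. Put $\hat k=\min(k,N+1-k)$ and $\Delta_k=N^{-2/3}\hat k^{-1/3}$. The ordered eigenvalues and unit eigenvectors of $H$ satisfy
$$|\lambda_k-\gamma_k^{\rm cl}|\prec\Delta_k,\qquad\|u_k\|_\infty^2\prec N^{-1},\qquad\#\{k:\lambda_k\in I\}\prec1+N|I|,\tag{2.1}$$
simultaneously for all $k$ and all intervals $I$. This holds uniformly over entry laws, possibly depending on $N$, with uniformly bounded moments.

**Smooth test functions** ([CES, Theorem 2.4], with $a=0$). For real $g\in H^2$ supported in $[-3,3]$, the CLT holds with variance $\mathcal V(g)$, and
$$|\operatorname{Var}\operatorname{Tr}g(H)-\mathcal V(g)|\le CN^{-1/3}\|g\|_{H^2}^2.\tag{2.2}$$
The constant in [CES] depends on $g$ only through its $H^2$ norm and the size of its support, so this form follows by homogeneity.

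**Two elementary inequalities.** For continuous $f$,
$$\sum_k k\,a_k(f)^2\le C\|f\|_{H^{1/2}}^2.\tag{2.3}$$
Indeed, by the conformal map $z+1/z$, the left side is a multiple of the least Dirichlet energy of an extension of $f|_{[-2,2]}$ to the plane. The Poisson extension to both half-planes is a competitor.

If $f$ has frequencies in $[-\Omega,\Omega]$, and $\mathbb R$ is partitioned into intervals $I$ of length $\ell$, then
$$\sum_I\sup_I|f|^2\le\int\big(\ell^{-1}|f|^2+2|ff'|\big)\le(\ell^{-1}+2\Omega)\|f\|^2.\tag{2.4}$$
Also $\|f\|_\infty\le\Omega^{1/2}\|f\|$. Thus, when $\Omega\le N^C$, events of negligible probability can be discarded in moment bounds for $\operatorname{Tr}f(H)$.

**Hermite functions.** Let $\varphi$ be the $L^2$-normalized positive multiple of $He_N(\sqrt Nx)e^{-Nx^2/4}$. It solves $\varphi''=-N^2q\varphi$, where $q=1+\frac1{2N}-\frac{x^2}4$. With $\kappa_x=|4-x^2|+N^{-2/3}$, we have on bounded sets
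$$|\varphi(x)|\le C\kappa_x^{-1/4},\qquad|\varphi'(x)|\le CN\kappa_x^{1/4}.\tag{2.5}$$
The first bound is classical [AW]. The second follows from it, the differential equation, and Taylor's formula on an interval of length $c/(N\sqrt{\kappa_x})$.

The zeros $\gamma_1<\dots<\gamma_N$ of $\varphi$ lie in $(-2,2)$ and satisfy
$$\frac1N\sum_{l\ne k}\frac1{\gamma_k-\gamma_l}=\frac{\gamma_k}2,\qquad|\gamma_k-\gamma_k^{\rm cl}|\prec\Delta_k,\qquad\Delta_k\prec\gamma_{k+1}-\gamma_k.\tag{2.6}$$
The identity is due to Stieltjes. The Prüfer angle obeys $\vartheta'=N\sqrt q+\frac{q'}{4q}\sin2\vartheta$, so the counting function of the zeros is $N$ times the semicircle distribution function, up to $O(\log N)$. This gives the second assertion, and Sturm comparison then gives the third.

## 3. The Gaussian ensembles

**Lemma 1.** *For $s>1/2$ and $\epsilon>0$, $\operatorname{Var}\operatorname{Tr}f(G)\le CN^\epsilon\|f\|_{H^s}^2$.*

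*Proof.* By a cutoff, (2.1) and density, we may assume that $s<1$ and that $f\in C_c^\infty(-3,3)$ is real.

*GUE.* The variance is $\frac12\iint(f(x)-f(y))^2K(x,y)^2\,dx\,dy$. By the Christoffel–Darboux formula,
$$K(x,y)=\frac{\varphi(x)\varphi'(y)-\varphi'(x)\varphi(y)}{N(x-y)}-\frac{\varphi(x)\varphi(y)}2 .$$
The region outside $[-4,4]^2$ contributes at most $C\|f\|_\infty^2\int_{|y|>4}K(y,y)dy$, and this integral is negligible. Inside, (2.5) gives
$$K(x,y)^2\le C\frac{(\kappa_y/\kappa_x)^{1/2}+(\kappa_x/\kappa_y)^{1/2}}{(x-y)^2}+C(\kappa_x\kappa_y)^{-1/2}.$$
Use $\kappa_y\le9\max(\kappa_x,|x-y|)$ and symmetry. The region $|x-y|\le\kappa_x$ contributes $C\|f\|_{H^{1/2}}^2$ to the term with $\kappa_y/\kappa_x$. The rest contributes at most $C\|f\|_\infty^2\int_{-4}^4\kappa_x^{-1}dx\le C\|f\|_\infty^2\log N$.

*GOE.* Take independent orthogonal ensembles of $N$ and $N+1$ points, both with weight $w(x)=e^{-Nx^2/4}$. By Forrester and Rains [FR], the even-ranked points of their union are distributed as the eigenvalues of our GUE.

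Let $F_i$ be the linear statistic of $f$ in ensemble $i$, let $n_i(x)$ be its number of points above $x$, and put $\sigma_i=(-1)^{n_i}$. The number of even-ranked points above $x$ is $(n_1+n_2)/2-(1-\sigma_1\sigma_2)/4$. Hence twice the GUE statistic equals $F_1+F_2+\frac12\int f'\sigma_1\sigma_2$. Conditioning on the first ensemble gives
$$\operatorname{Var}\Big(F_1+\tfrac12\int f'\sigma_1S\Big)\le4\operatorname{Var}_{\rm GUE}\operatorname{Tr}f,\qquad S:=\mathbb E\sigma_2.\tag{3.1}$$

We now estimate $S(x)=\mathbb E\prod_{j\le N+1}\operatorname{sgn}(x-y_j)$. Differentiate and use $\mathbb E\det(\sqrt N(x-G))=He_N(\sqrt Nx)$. This gives $S'=c_N\varphi$, where
$$c_N=2(N+1)\frac{\mathcal Z_N}{\mathcal Z_{N+1}}\big(N!\sqrt{2\pi N}\big)^{1/2},\qquad \mathcal Z_n=(2\pi)^{n/2}2^{n(n+1)/4}\prod_{j\le n}\frac{\Gamma(1+j/2)}{\Gamma(3/2)} .$$
Here $\mathcal Z_n$ is Mehta's integral for the weight $e^{-x^2/4}$. Stirling's formula gives $c_N\le C\sqrt N$. Writing $\varphi=-\varphi''/(N^2q)$, integrating by parts and using (2.5), we obtain
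$$|S(x)-S(0)|\le CN^{-1/2}\kappa_x^{-3/4}\qquad(|x|\le2-N^{-2/3}).\tag{3.2}$$

Moreover $\int Sw=0$. To see this, let $\Delta$ denote the Vandermonde product. The integral is proportional to
$$\int\Delta(y)\operatorname{sgn}\Delta(y,x)\,w(x)\prod_j w(y_j)\,dy\,dx .$$
We may replace $\Delta(y)$ by its antisymmetrization in all $N+2$ variables, which vanishes because its degree is too small. Together with (3.2), this gives $|S(0)|\le CN^{-1/2}$.

On $I_k=[\gamma^{\rm cl}_{k-1},\gamma_k^{\rm cl}]$ we have $\kappa_x\asymp(\hat k/N)^{2/3}$, and $|I_k|\asymp\Delta_k$. Using $|S|\le1$ for bounded $\hat k$, we conclude that
$$\sup_{I_k}|S|+\int_{I_k}|S'|\le C\hat k^{-1/2}.$$
On $[-3,-2]$ and $[2,3]$ the function $S$ is monotone, so the same bound holds there with $\hat k=1$.

By (2.1), $\sigma_1$ has $\prec1$ jumps in each of these intervals $I$. Integrate by parts on each $I$, after subtracting a value of $f$, and apply Cauchy–Schwarz. This gives
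$$\Big|\int f'\sigma_1S\Big|^2\prec\sum_I(\operatorname{osc}_If)^2\le C\|f\|_{H^s}^2 .$$
The last step is Morrey's inequality, $(\operatorname{osc}_If)^2\le C|I|^{2s-1}\iint_{I^2}|f(x)-f(y)|^2|x-y|^{-1-2s}$. The lemma now follows from (3.1). ∎

## 4. Matrices with a Gaussian component

From now on $\delta>0$ is small and fixed. In this section, constants in exponents are absolute.

**Proposition 2.** *Let $W$ be a Wigner matrix, whose laws may depend on $N$ with uniformly bounded moments. Let $G$ be independent of $W$, and let $N^{-5\delta}\le T\le1$. If $f$ is real with frequencies in $[-N^{1+\delta},N^{1+\delta}]$, then*
$$\operatorname{Var}\operatorname{Tr}f\big(e^{-T/2}W+\sqrt{1-e^{-T}}\,G\big)\le CN^{C_0\delta}\|f\|_{H^{1/2}}^2,$$
*where $C_0$ is an absolute constant.*

*Proof.* **Step 1: coupling.** For a vector $x$, write $x_{kl}=x_k-x_l$ and
$$b_k(x)=\frac1N\sum_{l\ne k}\frac1{x_{kl}}-\frac{x_k}2.$$
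Let $x(t)$ and $y(t)$ solve $dx=b(x)dt+\sqrt{2/(\beta N)}\,dB$ with the same Brownian motion. Start $x$ from the eigenvalues of $W$, and $y$ from those of an independent copy of $G$.

Strong solutions exist, do not collide for $t>0$, and have the law of the eigenvalues of the matrix Ornstein–Uhlenbeck process [AGZ, §4.3]. Thus $y$ is stationary, and $x(T)$ has the law of the spectrum in the proposition.

Let $\tau$ be the first time $t\ge T/2$ at which $|x_k-\gamma_k|$ or $|y_k-\gamma_k|$ is at least $N^\delta\Delta_k$ for some $k$. Apply (2.1) on a time grid of mesh $N^{-10}$, and use Weyl's inequality and the modulus of continuity of the matrix process between grid points. This shows that $\tau>T$ w.o.p. For $T/2\le t<\tau$, (2.6) gives
$$\|x-\gamma\|+\|y-\gamma\|\le CN^{-1/2+\delta},\qquad 0<\frac{x_{kl}}{\gamma_{kl}},\ \frac{y_{kl}}{\gamma_{kl}}\le N^{2\delta}.\tag{4.1}$$

Set
$$r_{kl}=\frac{y_{kl}}{\gamma_{kl}},\qquad Q=\frac1{2N}\sum_{k\ne l}\frac{(r_{kl}-1)^2}{r_{kl}}.$$
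Since $b(\gamma)=0$, we have $-\langle y-\gamma,b(y)\rangle=Q+\frac12\|y-\gamma\|^2$. The density of $y$ has logarithmic gradient $\beta Nb$ and vanishes on the walls of the Weyl chamber. By integration by parts, the left side has mean $1/\beta$. Hence, at every time,
$$\mathbb EQ\le1.\tag{4.2}$$

**Step 2: a polynomial approximation to $x-y$.** Define a symmetric matrix $A$ by
$$(Av)_k=\frac{v_k}2+\frac1N\sum_{l\ne k}\frac{v_k-v_l}{\gamma_{kl}^2}.$$
For a polynomial $P$, write $P(\gamma)=(P(\gamma_k))_k$. With brackets denoting divided differences, (2.6) gives
$$(AP(\gamma))_k=\frac{P(\gamma_k)+\gamma_kP'(\gamma_k)}2-\frac1N\sum_{l\ne k}P[\gamma_k,\gamma_k,\gamma_l].\tag{4.3}$$
After adding and subtracting the term $l=k$, the last sum is a polynomial in $\gamma_k$ of degree at most $\deg P-2$. So $A$ is triangular on polynomials, with eigenvalues $\frac12,\frac22,\dots,\frac N2$.

Let $d=\lceil N^{12\delta}\rceil$, and let $\Pi$ be the orthogonal projection onto $\{P(\gamma):\deg P<d\}$. Then $\Pi$ commutes with $A$. We have $A\le d/2$ on its range and $A\ge d/2$ on its kernel.

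Let $I_*=[-2-d^{-2}/10,\,2+d^{-2}/10]$ and $\deg P<d$. By Markov's inequality for polynomials, $|P|\ge\frac12\max_{I_*}|P|$ on a subinterval of $[-2,2]$ of length $cd^{-2}$. That subinterval contains at least $cNd^{-3}$ of the $\gamma_k$. Therefore
$$\max_{I_*}|P^{(j)}|\le Cd^{2j+3/2}N^{-1/2}\|P(\gamma)\|.\tag{4.4}$$

Define an adapted process $\psi(t)\in\operatorname{Ran}\Pi$ by
$$\dot\psi=-A\psi+\sqrt d\,\Pi(x-y-\psi),\qquad\psi(T/2)=0 .$$
Let $\Psi=\Psi_t$ be the polynomial of degree less than $d$ with $\Psi(\gamma)=\psi$. Before time $\tau$, Duhamel's formula and (4.1) give $\|\psi\|\le CN^{-1/2+\delta}$. By (4.4),
$$\max_{I_*}\big(|\Psi^{(j)}|+|\dot\Psi^{(j)}|\big)\le d^C/N\qquad(0\le j\le4).\tag{4.5}$$
Put $\tilde y=y+\Psi(y)$ and $w=x-\tilde y$. We claim that
$$\mathbb E\big[\mathbf 1_{\tau>T}\|w(T)\|^2\big]\le d^CN^{-2}.\tag{4.6}$$

**Step 3: proof of (4.6).** We work before time $\tau$. Let $\mathcal E$ denote any vector of norm at most $d^CN^{-3/2}$. Products of vectors are taken coordinatewise. We have the exact identity
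$$\frac1{\tilde y_{kl}}=\frac1{y_{kl}(1+\Psi'(y_k))}+\frac{\Psi[y_k,y_k,y_l]}{(1+\Psi'(y_k))(1+\Psi[y_k,y_l])}.$$
Sum over $l$. In the nonsingular terms, discard the part quadratic in $\Psi$ and replace $y$ by $\gamma$. By (4.1), (4.3) and (4.5),
$$b(\tilde y)=\frac{b(y)}{1+\Psi'(y)}-A\psi+\mathcal E,\qquad\dot\Psi(y)=-A\psi+\sqrt d\,\Pi w+\mathcal E .$$
Let $\alpha=(1+\Psi')^{-1}-(1+\Psi')$, so that $|\alpha|+|\alpha'|\le d^C/N$ on $I_*$. Itô's formula gives
$$dw=\big[b(x)-b(\tilde y)-\sqrt d\,\Pi w+\alpha(y)b(y)+\mathcal E\big]dt-\sqrt{\tfrac2{\beta N}}\,\Psi'(y)\,dB.\tag{4.7}$$

The first term is dissipative:
$$\langle w,b(x)-b(\tilde y)\rangle=-\mathcal D-\tfrac12\|w\|^2,\qquad\mathcal D=\frac1{2N}\sum_{k\ne l}\frac{w_{kl}^2}{x_{kl}\tilde y_{kl}} .$$
By (4.1), $x_{kl}\tilde y_{kl}\le2N^{4\delta}\gamma_{kl}^2$. Hence
$$\mathcal D+\tfrac12\|w\|^2\ge\tfrac12N^{-4\delta}\langle w,Aw\rangle\ge2\sqrt d\,\|(1-\Pi)w\|^2.\tag{4.8}$$

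For the singular forcing term, write $b(y)=b(y)-b(\gamma)$ and $\alpha_k=\alpha(y_k)$. Then
$$\langle w,\alpha(y)b(y)\rangle=\frac1{2N}\sum_{k\ne l}\big(\alpha_kw_{kl}+(\alpha_k-\alpha_l)w_l\big)\frac{1-r_{kl}}{y_{kl}}-\frac12\sum_k\alpha_kw_k(y_k-\gamma_k).$$
Apply Cauchy–Schwarz. For the part containing $w_{kl}$, use $x_{kl}\tilde y_{kl}/y_{kl}^2\le2N^{2\delta}/r_{kl}$. For the part containing $w_l$, use $|\alpha_k-\alpha_l|\le d^C|y_{kl}|/N$ and $r_{kl}\le N^{2\delta}$. The result is
$$|\langle w,\alpha(y)b(y)\rangle|\le d^CN^{-1}(\mathcal D^{1/2}+\|w\|)(1+Q)^{1/2}.$$

The noise in (4.7) has total quadratic variation rate at most $d^CN^{-2}$. Young's inequality and (4.8) therefore bound the drift of $\|w\|^2$ by
$$-\mathcal D-\tfrac12\|w\|^2-2\sqrt d\,\|\Pi w\|^2+d^CN^{-2}(1+Q)\le-2\sqrt d\,\|w\|^2+d^CN^{-2}(1+Q).$$
On $\{\tau>T/2\}$ we have $\|w(T/2)\|\le1$. Apply Itô's formula to $e^{2\sqrt d\,t}\|w\|^2$ on $[T/2,T\wedge\tau]$, take expectations, and use (4.2). The left side of (4.6) is at most $e^{-\sqrt dT}+d^CN^{-2}$. Since $\sqrt d\,T\ge N^\delta$, this proves (4.6).

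**Step 4: replacing $x$ by $\tilde y$.** Work at time $T$ on the event $\{\tau>T\}$. Write $f(x_k)-f(\tilde y_k)=f'(z_k)w_k$, with $z_k$ between $x_k$ and $\tilde y_k$. Since $|z_k-\gamma_k|\le d^C\Delta_k$, an interval of length $1/N$ contains at most $d^C$ of the $z_k$. By (2.4),
$$\sum_k|f'(z_k)|^2\le d^CN\|f'\|^2\le d^CN^2\|f\|_{H^{1/2}}^2 .$$
Together with (4.6), this gives
$$\mathbb E\,\mathbf 1_{\tau>T}\Big|\sum_kf(x_k)-\sum_kf(\tilde y_k)\Big|^2\le d^C\|f\|_{H^{1/2}}^2.\tag{4.9}$$

**Step 5: removing the random shift.** The shift $\Psi$ is correlated with $y$. We deal with this by expanding in deterministic test functions.

Multiply $N\Psi$ by a cutoff at scale $d^{-2}$. This gives a function $\Theta$ supported in $I_*$, equal to $N\Psi$ at every $y_k$, with $\|\Theta\|_{C^4}\le d^C$. Fix $\chi\in C_c^\infty$ equal to $1$ on $[-1,1]$, and write
$$\chi(\zeta N^{-\delta})\,\Theta(x)\int_0^1e^{i\theta\zeta\Theta(x)}d\theta=\iint m(p,q)e^{ipx+iq\zeta}\,dp\,dq .$$
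Four integrations by parts give the deterministic bound $|m(p,q)|\le d^C(1+|p|+|q|)^{-4}$. Set $\zeta=\xi/N$ in the Fourier representation of $f$. This yields
$$f\Big(x+\frac{\Theta(x)}N\Big)-f(x)=\iint m(p,q)g_{p,q}(x)\,dp\,dq,\qquad g_{p,q}(x)=\frac{e^{ipx}}Nf'\Big(x+\frac qN\Big).\tag{4.10}$$

We claim that
$$\big(\mathbb E|\operatorname{Tr}g_{p,q}(G)|^2\big)^{1/2}\le d^C(1+|p|)\|f\|_{H^{1/2}}.\tag{4.11}$$
The variance is controlled by Lemma 1 with $s=\frac12+\delta$. For the mean, let $h(x)=e^{ipx}f(x+q/N)$, so that $g_{p,q}=(h'-iph)/N$. The trace of $ph/N$ is at most $|p|\|f\|_\infty$ in modulus. Gaussian integration by parts in the direction of the identity matrix gives
$$N^{-1}\mathbb E\operatorname{Tr}h'(G)=\tfrac\beta2\operatorname{Cov}(\operatorname{Tr}h(G),\operatorname{Tr}G).$$
Since $\operatorname{Var}\operatorname{Tr}G=2/\beta$, another use of Lemma 1 proves (4.11).

By (4.10), (4.11) and Minkowski's inequality, $\mathbf 1_{\tau>T}\sum_k(f(\tilde y_k)-f(y_k))$ has $L^2$ norm at most $d^C\|f\|_{H^{1/2}}$. Combine this with (4.9), and apply Lemma 1 to $\sum_k f(y_k)$. ∎

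## 5. Removing the Gaussian component

**Proposition 3.** *For any Wigner matrix $H$ and real $f$ with frequencies in $[-N^{1+\delta},N^{1+\delta}]$,*
$$\operatorname{Var}\operatorname{Tr}f(H)\le CN^{C_0\delta}\|f\|_{H^{1/2}}^2.$$

*Proof.* Normalize $\|f\|=1$. For $0\le t\le\frac12$, define $H^t=N^{-1/2}X^t$ by
$$X^t_{ab}=\frac{\iota_{ab}X_{ab}}{1-t}+\sqrt{tN}\,G_{ab}\quad(a<b),\qquad X^t_{aa}=X_{aa}+\sqrt{tN}\,G_{aa}.$$
The $\iota_{ab}$ are independent Bernoulli variables with mean $(1-t)^3$. Then $H^0=H$, and $H^t=\sqrt{1-t}\,W+\sqrt t\,G$ for a Wigner matrix $W$ with uniformly bounded moments. All real moments of $X^t_{ab}$ of order at most three are independent of $t$.

Let $v(t)=\operatorname{Var}\operatorname{Tr}f(H^t)$. We show that, for each fixed $k\ge1$,
$$\sup_{0\le t\le1/2}|v^{(k)}(t)|\le C_kN^{3+4\delta k}.\tag{5.1}$$

*One entry.* Let $\phi$ be a smooth function on $\mathbb F=\mathbb R^\beta$ with polynomially bounded derivatives, and let $j\ge1$. By the chain rule and the heat equation, $\partial_t^j\mathbb E\phi(X_{ab}^t)$ is a sum of integrals of derivatives of $\phi$ of order at most $2j$. This functional annihilates cubic polynomials. Subtract the cubic Taylor polynomial of $\phi$ at $0$ and use the integral remainder. We get
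$$\partial_t^j\mathbb E\phi(X^t_{ab})=\sum_{4\le|\alpha|\le4j}\int\partial^\alpha\phi\,d\nu_{\alpha,j,t}.\tag{5.2}$$
The signed measures $\nu_{\alpha,j,t}$ have all absolute moments bounded uniformly in $t$ and $N$. For a diagonal entry, the heat equation gives the same formula with $|\alpha|=2j$.

*Derivatives of the trace.* Let $\eta=N^{-1-\delta}$ and $\hat g=e^{\eta|\xi|}\hat f$, so that $\|g\|\le e$. With $R(E)=(H^t-E-i\eta)^{-1}$,
$$F:=\operatorname{Tr}f(H^t)=\frac1\pi\int g(E)\operatorname{Im}\operatorname{Tr}R(E)\,dE .$$
The spectral decomposition and (2.1) give $\max_{a,b}|R_{ab}(E)|\prec N^\delta/(1+|E|)$, simultaneously in $E$. By the resolvent identity, this remains true if at most $k$ entries of $X^t$, and their transposes, are replaced by arbitrary values of size at most $N^{1/10}$.

A derivative of $\operatorname{Tr}R$ of order $n$ in the entries of $X^t$ is $N^{-n/2}$ times a sum of $O(N)$ products of $n+1$ resolvent entries. So, for all these matrices,
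$$|\partial^\alpha F|\prec N^{1+\delta-(1/2-\delta)|\alpha|}.\tag{5.3}$$
For arbitrary Hermitian matrices, Duhamel's formula gives $|\partial^\alpha F|\le N^{C_\alpha}$. Exceptional events, and the tails $|z|>N^{1/10}$ of the measures in (5.2), therefore contribute negligibly.

*Summation.* Differentiate the product law of the entries $k$ times. Each term involves at most $k$ distinct entries. By (5.2) and (5.3), each off-diagonal entry involved contributes a factor $N^{-2+4\delta}$ and has at most $N^2$ positions. Each diagonal entry contributes $N^{-1+2\delta}$ and has $N$ positions. Applying this to $\mathbb EF$ and $\mathbb EF^2$ proves (5.1).

*Extrapolation.* Take $t_0=N^{-5\delta}$ and a fixed integer $k\ge3/\delta$. The $k$-th finite difference formula gives
$$\Big|v(0)+\sum_{j=1}^k(-1)^j\binom kjv(jt_0)\Big|\le t_0^k\sup|v^{(k)}|\le C_k .$$
Proposition 2 bounds each $v(jt_0)$. The choice of $k$ affects the multiplicative constant but not $C_0$. ∎

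## 6. Frequencies above $N^{1+\delta}$

Put $\sigma=\delta/10$ and $\epsilon=\sigma/100$.

### 6.1 Approximate eigenvectors have no arithmetic structure

For $\zeta\in\mathbb F$ and an independent copy $Z'$ of $Z$, let
$$\omega(\zeta)=1-\big|\mathbb Ee^{i\operatorname{Re}(\bar\zeta Z)}\big|^2=\tfrac12\mathbb E\big|1-e^{i\operatorname{Re}(\bar\zeta(Z-Z'))}\big|^2 .$$
The function $\sqrt\omega$ is even and subadditive, and $\omega(\zeta)\asymp|\zeta|^2$ for $|\zeta|\le c_0$.

Tile $\mathbb F$ by closed cubes of diameter $c_0$, and choose a minimizer of $\omega$ in each. Let $\Gamma$ consist of these points and their complex conjugates. If $\zeta_*$ is the chosen point in the cube of $\zeta$, then $c|\zeta-\zeta_*|^2\le\omega(\zeta-\zeta_*)\le4\omega(\zeta)$. Thus
$$\operatorname{dist}(\zeta,\Gamma)^2\le C\omega(\zeta)\le C\min(1,|\zeta|^2).\tag{6.1}$$
By volume comparison, $\Gamma^N$ has at most $(C(1+R/\sqrt N))^{\beta N}$ points of norm at most $3R$.

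**Lemma 4.** *The following holds w.o.p. Let $w_1,w_2\in\mathbb F^N$ be any orthonormal vectors with $\|w_j\|_\infty\le N^{-1/2+\sigma/2}$ and $\|(H-E_j)w_j\|\le1/N$ for some $E_j\in[-3,3]$. Then every real combination $v=t_1w_1+t_2w_2$ with $N^{-1}\le\|v\|\le N^{1-2\sigma}$ satisfies*
$$\operatorname{dist}(v,\Gamma^N)\ge N^{-\sigma}\min(\|v\|,\sqrt N).$$

*Proof.* By symmetry and a dyadic union bound, assume $|t_1|\ge|t_2|$ and $R\le\|v\|\le2R$ for a fixed $R$. Put
$$\rho=N^{-\sigma}\min(1,\sqrt N/R)\ge N^{-1/2+\sigma}.$$

*A net.* Consider the deterministic set of all $(w_1,w_2,E_1,E_2)$ that satisfy the conditions not involving $H$ and admit a violating $v$. Such a $v$ lies within $2\rho R$ of one of at most $(CN^{-\sigma}/\rho)^{\beta N}$ points of $\Gamma^N$. Specify that point, specify $w_2$ and the $E_j$ to precision $\rho$, and specify the $t_j$ to precision $\rho R$. This determines $w_1=(v-t_2w_2)/t_1$ to precision $C\rho$. Hence the set has a $C\rho$-net, consisting of its own points, of size at most
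$$N^C(CN^{-\sigma}\rho^{-2})^{\beta N}.\tag{6.2}$$
If the conclusion fails and $\|H\|\le3$, then some net point satisfies $\|(H-E_j)w_j\|\le C\rho$ for $j=1,2$.

*A fixed net point.* There is a set $S$ of at most $2N/\log N$ coordinates on which the Gram matrix of $w_1,w_2$ is at least $(2\log N)^{-1}$ times the identity. Indeed, select each coordinate with probability $1/\log N$ and use Chebyshev's inequality: each Gram entry has variance at most $N^{-1+\sigma}$.

Condition on all entries except those between $S^c$ and $S$. The vectors
$$Y_a=\sqrt N\big(((H-E_1)w_1)_a,\ ((H-E_2)w_2)_a\big)\in\mathbb R^{2\beta},\qquad a\notin S,$$
are then independent. For $|\theta|\le cN^{1/2-\sigma/2}$, the behaviour of $\omega$ near $0$ gives
$$|\mathbb Ee^{i\langle\theta,Y_a\rangle}|\le e^{-c|\theta|^2/\log N}.$$
Average over a Gaussian $\theta$ with covariance $2\rho^{-2}I$. It leaves the stated range with probability at most $Ce^{-cN^\sigma}$. Hence
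$$\mathbb Ee^{-|Y_a|^2/\rho^2}\le(C\rho^2\log N)^\beta .$$
By the exponential Markov inequality, and since $\rho^{-2\beta|S|}\le e^{CN}$,
$$\mathbb P\Big(\sum_{a\notin S}|Y_a|^2\le C\rho^2N\Big)\le(C\rho^2\log N)^{\beta N}.$$
Multiplying by (6.2) gives $N^C(CN^{-\sigma}\log N)^{\beta N}$, which is negligible. ∎

### 6.2 Sparse resampling

**Proposition 5.** *Let $N^{1+\delta}\le\Omega\le N^{2-\delta}$, and let $f$ have frequencies in $\Omega/2\le|\xi|\le2\Omega$. Then, for every $D$,*
$$|\mathbb E\operatorname{Tr}f(H)|\le C_DN^{-D}\|f\|,\qquad\mathbb E|\operatorname{Tr}f(H)|^2\le CN^\delta\Omega\|f\|^2 .$$

*Proof.* **Step 1: resampling and clusters.** Put $M=N^{4\sigma}\max(1,N^3/\Omega^2)$ and $p=M/N^2$. Then
$$M\le N^{1-16\sigma},\qquad\Omega M/N^2\le N^{-6\sigma},\qquad p\min(\Omega^2/N,N^2)=N^{4\sigma}.\tag{6.3}$$
Start from a copy $H^0$ of the Wigner matrix. Resample each entry above the diagonal, independently, with probability $p$. The result $H=H^0+V$ has the same law as $H^0$. Given $H^0$, the entries $V_{ab}$, $a<b$, are independent.

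Let $\lambda_k^0,u_k$ be the eigenpairs of $H^0$. The following hold w.o.p.:

- the conclusion of Lemma 4 for $H^0$;
- $\|H^0\|\le3$, $|H^0_{ab}|\le N^{-1/2+\epsilon}$ and $\|u_k\|_\infty^2\le N^{-1+\epsilon}$;
- each interval of length $\ell$ contains at most $N^{\epsilon/2}(1+N\ell)$ eigenvalues.

Until Step 5 we condition on such an $H^0$. All estimates are uniform in it.

Cut the spectrum of $H^0$ at every gap of length at least $g=N^{-1-\epsilon}$. This divides the indices into *clusters* $I$. A cluster of size $r$ satisfies $r\le N^{\epsilon/2}(1+rN^{-\epsilon})$, so $r\le2N^{\epsilon/2}\le N^\epsilon$. Its eigenvalues span an interval of length at most $1/N$.

Let $U_I$ have columns $u_k$, $k\in I$. Let $D_I=\operatorname{diag}(\lambda_k^0)_{k\in I}$, and let $E_I$ be one of these eigenvalues. Define
$$X_I=U_I^*VU_I,\qquad T_I(\xi)=\sum_{k\in I}e^{i\xi\lambda_k(H)} .$$
We will prove that, for $I\ne J$ and $|\xi|,|\xi'|\in[\Omega/2,2\Omega]$,
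$$\mathbb E[T_I(\xi)\mid H^0]\quad\text{and}\quad\mathbb E[T_I(\xi)T_J(\xi')\mid H^0]\quad\text{are negligible.}\tag{6.4}$$

**Step 2: a characteristic function bound.** Let $\mathsf C=U_IC_IU_I^*+U_JC_JU_J^*$, where $C_I,C_J$ are Hermitian over $\mathbb F$. Suppose that $\Lambda=\|\mathsf C\|_{\rm HS}$ lies in $[\Omega N^{-\epsilon},4\Omega]$. We claim that, for every monomial $m(V)$ of bounded degree in the entries of $V$,
$$|\mathbb E\,m(V)e^{i\operatorname{Tr}\mathsf CV}|\le Ce^{-N^\sigma/2}.\tag{6.5}$$

Unit vectors $w$ in the range of $U_I$ satisfy $\|w\|_\infty\le N^{-1/2+\epsilon}$ and $\|(H^0-E_I)w\|\le1/N$, and likewise for $J$. The columns $v^b$ of $2\mathsf C/\sqrt N$ satisfy
$$\|v^b\|\le3\Lambda N^{-1+\epsilon}\le N^{1-2\sigma},\qquad\sum_b\|v^b\|^2=4\Lambda^2/N .$$
So Lemma 4 applies to each column of norm at least $1/N$. The other columns have total squared norm at most $1/N$. Hence
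$$\sum_{a,b}\operatorname{dist}(2\mathsf C_{ab}/\sqrt N,\Gamma)^2\ge cN^{-2\sigma-2\epsilon}\min(\Lambda^2/N,N^2).$$
Since $|\mathsf C_{aa}|\le2\Lambda N^{-1+2\epsilon}$, the diagonal terms sum to at most $CN^{-1+4\epsilon}\min(\Lambda^2/N,N^2)$. Using $\bar\Gamma=\Gamma$, (6.1) and (6.3), we obtain
$$p\sum_{a<b}\omega(2\mathsf C_{ab}/\sqrt N)\ge N^\sigma .$$

The expectation in (6.5) factors over the entries. An entry not occurring in $m$ gives a factor of modulus at most $1-p+p\sqrt{1-\omega}\le e^{-p\omega/2}$, where $\omega=\omega(2\mathsf C_{ab}/\sqrt N)$. The boundedly many remaining factors are $O(1)$. This proves (6.5).

**Step 3: expansion of $T_I$.** The conditional mean of $V$ is $-p$ times the off-diagonal part of $H^0$. Its norm is at most $4p\le4\sqrt MN^{-3/2}$. Also, $u_k^*Vu_l$ is a sum of at most $N^2$ independent terms, whose $j$-th absolute moments are at most $C_jp(N^{-3/2+2\epsilon})^j$. By Rosenthal's inequality, the event
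$$\mathcal B=\Big\{\max_{k,l}|u_k^*Vu_l|\le\sqrt M\,N^{-3/2+3\epsilon}\Big\}$$
holds w.o.p.

On $\mathcal B$ we use analytic perturbation theory [Ka]. Surround cluster $I$ by the curve at distance $g/3$ from the convex hull of its eigenvalues. This curve has length $O(1/N)$. For $\zeta$ on it, put $R_z=(H^0+zV-\zeta)^{-1}$. Then $\|R_0\|\le3/g$ and $\operatorname{Tr}|R_0|\le N^{1+2\epsilon}$. Hence
$$\big\||R_0|^{1/2}V|R_0|^{1/2}\big\|_{\rm HS}\le(M/N)^{1/2}N^{5\epsilon}.$$

Let $\varrho=(N/M)^{1/2}N^{-7\epsilon}\ge N^{7\sigma}$. For complex $|z|\le\varrho$, the Neumann series converges and gives $\|R_z-R_0\|\le CN^{1-\epsilon}$. So the Riesz projection $P(z)$ of the curve is analytic, and
$$\|P(z)-P(0)\|\le CN^{-\epsilon},\qquad\|(H^0+zV-E_I)P(z)\|\le CN^{-1+\epsilon}.$$
Consequently the matrix
$$B(z)=(U_I^*P(z)U_I)^{-1}U_I^*(H^0+zV)P(z)U_I=\sum_{j\ge0}z^jB_j$$
is analytic and satisfies $\|B(z)-E_I\|\le CN^{-1+\epsilon}$. It represents the restriction of $H^0+zV$ to $\operatorname{Ran}P(z)$ in the basis $P(z)U_I$. No eigenvalue crosses any of the curves for $0\le z\le1$. Thus $T_I(\xi)=\operatorname{Tr}e^{i\xi B(1)}$.

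Since $U_I^*P'(0)U_I=0$, we have $B_0=D_I$ and $B_1=X_I$. By the Neumann series, each $B_j$ is a homogeneous polynomial of degree $j$ in the entries of $V$, with coefficients $O(N^{C_j})$. Cauchy's estimate and (6.3) give, on $\mathcal B$,
$$\|B_j\|\le CN^{-1+\epsilon}\varrho^{-j}\quad(j\ge1),\qquad\Omega\sum_{j\ge2}\|B_j\|\le N^{-5\sigma}.$$

Fix $D$. Truncate $\sum_{j\ge2}B_j$ at a large fixed order $K$. Expand the exponential around the Hermitian matrix $D_I+X_I$ by Duhamel's formula, also to order $K$. For $K$ large enough, this gives $T_I=\tilde T_I+O(N^{-D})$ on $\mathcal B$. Here $\tilde T_I$ is a superposition, with coefficients of total mass at most $N^{C_K}$, of functions
$$m(V)\,\Phi_I(X_I),\qquad\Phi_I(X)=\prod_{l}\big(e^{is_l\xi(D_I+X)}\big)_{a_lb_l},\quad s_l\ge0,\quad\sum_l s_l=1,\tag{6.6}$$
where $m$ is a monomial of degree at most $K^2$.

Formula (6.6) defines $\tilde T_I$ for all $V$, and its moments are polynomially bounded in $N$. So the complement of $\mathcal B$ contributes negligibly. Since $D$ is arbitrary, (6.4) follows once we show that
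$$\mathbb E\,m(V)\Phi_I(X_I)\Phi_J(X_J)\quad\text{is negligible}\tag{6.7}$$
for monomials of bounded degree. We allow $\Phi_J\equiv1$, which covers the first assertion in (6.4).

**Step 4: proof of (6.7).** Regard $\Phi=\Phi_I\Phi_J$ as a function on the Euclidean space of pairs of Hermitian matrices over $\mathbb F$. Its dimension is $n\le2N^{2\epsilon}$. The function $\Phi$ is entire, and
$$|\Phi(X+iX')|\le e^{3\Omega\|X'\|_{\rm HS}}.$$
By the Paley–Wiener–Schwartz theorem, its frequencies $(C_I,C_J)$ have norm at most $3\Omega$.

Adding $t$ times the identity to $X_I$ multiplies $\Phi$ by $e^{it\xi}$. So every frequency satisfies $\operatorname{Tr}C_I=\xi$, and therefore has norm at least $\frac12\Omega N^{-\epsilon/2}$. Thus (6.5) applies at all points within distance $1$ of the frequencies of $\Phi$.

In orthonormal coordinates, let $\chi(X)=\prod_{l\le n}\operatorname{sinc}^2(X_lN^{-D'})$, with $D'$ large and fixed. Its frequencies lie in the unit ball, and
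$$\int\chi=(\pi N^{D'})^n,\qquad 0\le1-\chi\le N^{-2D'}\|X\|_{\rm HS}^2 .$$
Inserting $\chi$ in (6.7) therefore costs $O(N^{C-2D'})$. Fourier inversion and (6.5) give
$$|\mathbb E\,m(V)(\Phi\chi)(X_I,X_J)|\le C\,(C\Omega N^{D'})^n\,e^{-N^\sigma/2}.$$
This is negligible because $2\epsilon<\sigma$. Since $D'$ is arbitrary, (6.7) and (6.4) follow.

**Step 5: conclusion.** Integrate (6.4) against $\hat f$, using $\|\hat f\|_{L^1}\le C\Omega^{1/2}\|f\|$, and sum over clusters. This proves the bound on the mean. It also shows that pairs of distinct clusters contribute negligibly to the second moment.

The terms with $I=J$ sum to at most $N^\epsilon\sum_k|f(\lambda_k(H))|^2$. By (2.1) and (2.4), the expectation of this is at most $CN^{2\epsilon}\Omega\|f\|^2$. ∎

### 6.3 All higher frequencies

**Proposition 6.** *For every $\Omega\ge N^{1+\delta}$ and every $f$ with frequencies in $\Omega/2\le|\xi|\le2\Omega$,*
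$$\mathbb E|\operatorname{Tr}f(H)|^2\le CN^{3\delta}\Omega\|f\|^2.$$

*Proof.* It remains to treat $\Omega>1/\ell$, where $\ell=N^{-2+\delta}$. We first prove the Wegner estimate
$$\sup_E\ \mathbb E\,\#\{k:|\lambda_k-E|\le\ell\}\le CN^{-1+3\delta}.\tag{6.8}$$

Take a Schwartz function $\phi\ge\mathbf 1_{[-1,1]}$ with frequencies in $[-1,1]$, and put $h(x)=\phi((x-E)/\ell)$. Let $k_0$ be a Schwartz function with $\hat k_0=1$ on $[-1,1]$, and put $k_N(x)=N^{1+\delta}k_0(N^{1+\delta}x)$. By (2.1),
$$|\operatorname{Tr}(h*k_N)(H)|\le\|h\|_{L^1}\sup_x\sum_j|k_N(\lambda_j-x)|\prec\ell N^{1+\delta}.$$
The function $h-h*k_N$ has frequencies in $N^{1+\delta}\le|\xi|\le N^{2-\delta}$. Apply Proposition 5 to its $O(\log N)$ dyadic pieces. Its expected trace is negligible, which proves (6.8).

Now Cauchy–Schwarz, (6.8) and (2.4) give
$$\mathbb E|\operatorname{Tr}f(H)|^2\le N\,\mathbb E\sum_k|f(\lambda_k)|^2\le CN^{3\delta}(\ell^{-1}+4\Omega)\|f\|^2 .\qquad∎$$

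## 7. Proofs of the main results

**Proof of Theorem B.** Use sharp frequency cutoffs to write $f=f_0+f_1+\sum_\Omega f_\Omega$, where:

- $f_0$ has frequencies $|\xi|\le N^{1/20}$;
- $f_1$ has frequencies $N^{1/20}<|\xi|\le N^{1+\delta}$;
- $f_\Omega$ has frequencies $\Omega<|\xi|\le2\Omega$, for $\Omega=2^jN^{1+\delta}$, $j\ge0$.

The series converges uniformly because $\hat f\in L^1$.

Multiply $f_0$ by a fixed cutoff that is supported in $[-3,3]$ and equals $1$ near $[-2,2]$. By (2.1), this changes the variance negligibly. Then (2.2) and (2.3) give
$$\operatorname{Var}\operatorname{Tr}f_0(H)\le C\|f\|_{H^{1/2}}^2+CN^{-1/3+1/5}\|f\|^2 .$$
Propositions 3 and 6 give
$$\operatorname{Var}\operatorname{Tr}f_1(H)\le CN^{C_0\delta-(2s-1)/20}\|f\|_{H^s}^2,$$
$$\sum_\Omega\big(\operatorname{Var}\operatorname{Tr}f_\Omega(H)\big)^{1/2}\le CN^{3\delta/2}\sum_\Omega\Omega^{1/2-s}\|f\|_{H^s}\le CN^{3\delta/2-(s-1/2)}\|f\|_{H^s}.$$
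Choose $\delta$ so small that both exponents are negative. This proves the variance bound.

For the CLT, approximate $f$ in $H^s$ by smooth compactly supported functions, as in [Sh]. The CLT holds for these by [CES] and a cutoff. The variance bound controls the error uniformly in $N$, and $\mathcal V$ is continuous by (2.3). ∎

**Proof of Theorem A.** We may assume $s\le1$. Choose $\chi_p\in C_c^\infty$ equal to $1$ near $[-2\sqrt{b_p},2\sqrt{b_p}]$ and supported where $f_p$ agrees with an $H^s$ function. Fix $\eta>0$. By mollification and polynomial approximation in $C^1$, there are polynomials $P_p$ with $\|\chi_p(f_p-P_p)\|_{H^s}\le\eta$.

The matrix $H_p$ is a Wigner matrix of size $|B_p|$ multiplied by $(|B_p|/L)^{1/2}\to\sqrt{b_p}$. These dilations are uniformly bounded on $H^s$. Theorem B therefore gives
$$\operatorname{Var}\operatorname{Tr}\big(\chi_p(f_p-P_p)\big)(H_p)\le C\eta^2$$
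for all large $L$. The trace of $(1-\chi_p)(f_p-P_p)$ at $H_p$ vanishes w.o.p. and has polynomially bounded moments, so it tends to $0$ in $L^2$.

Thus, for large $L$, the vector (1.1) is within $C\eta$ in $L^2$ of the corresponding vector for the $P_p$. Borodin's theorem applies to the latter. Since $0\le c(t_p,t_q)b_{pq}/\sqrt{b_pb_q}\le1$, inequality (2.3) shows that (1.2) for the $P_p$ tends to (1.2) for the $f_p$ as $\eta\to0$. Let $L\to\infty$ and then $\eta\to0$. ∎

**Proof of Corollary D.** Assume $r<1/2$, and let $(e_k)_{k\ge0}$ be the cosine basis of $L^2(I)$. The squared $H^{-r}(I)$ norm of $h$ is comparable to $\sum_k(1+k)^{-2r}\langle h,e_k\rangle^2$.

For a centered height function $h$, the coefficient $\langle h,e_k\rangle$ is the centered linear statistic of $F_k(x)=\int_{-\infty}^xe_k\mathbf 1_I$. Any finite set of these coefficients converges jointly by Theorem A. For $k\ge1$, the function $F_k$ is supported in $\bar I$, and interpolation between $L^2$ and $H^1$ gives $\|F_k\|_{H^s}\le Ck^{s-1}$.

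Take $\frac12<s<\frac12+r$. By Theorem B, the modes $k>K$ have expected squared norm at most $C\sum_{k>K}k^{2s-2-2r}$. This tends to $0$ as $K\to\infty$, uniformly in $L$, which proves the corollary. ∎

**Proof of Theorem C.** We construct integers $1=N_0<N_1<\cdots$ and functions $f_j\in C_c^\infty(-3,3)$ with
$$\|f_j\|_\infty\le\eta_j:=2^{-j}/N_{j-1},\qquad\|f_j\|_{H^{1/2}}\le2^{-j}.$$

Suppose that $F=f_1+\dots+f_{j-1}$ has been chosen. Let $g$ be $\frac12\eta_jT_k(x/2)$, with $T_k$ the Chebyshev polynomial, cut off so close to $[-2,2]$ that $\|g\|_\infty\le\eta_j$. Then $\mathcal V(F+g)\to\infty$ as $k\to\infty$. By the CLT for smooth functions, we can choose $k$, and then $N_j>N_{j-1}$, so that the centered trace of $F+g$ in dimension $N_j$ exceeds $j$ in modulus with probability at least $1/2$.

The set $\Sigma$ of all possible eigenvalues in dimension $N_j$ is finite. Finite sets have zero $H^{1/2}$ capacity: there are smooth functions $0\le\chi\le1$, equal to $1$ on $\Sigma$, with arbitrarily small $H^{1/2}$ norm. Take $f_j=g\chi$, with $\chi$ chosen so that $\|f_j\|_{H^{1/2}}\le2^{-j}$. In dimension $N_j$, the traces of $f_j$ and $g$ coincide almost surely.

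The sum $f=\sum_j f_j$ is continuous, compactly supported and in $H^{1/2}$. By (2.3), $\mathcal V(f)<\infty$. The terms $f_i$ with $i>j$ change the centered trace in dimension $N_j$ by at most $2$. Hence, for every $j$, the centered trace of $f$ in dimension $N_j$ exceeds $j-2$ in modulus with probability at least $1/2$. ∎
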